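# Stability conditions on Kuznetsov components of complete intersections in homogeneous varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that stability conditions can be induced along functors that are exact only up to a small error in phase. Applying this to a Frobenius morphism, we construct Bridgeland stability conditions, with full numerical support, on the Kuznetsov component of every smooth Fano complete intersection in a rational homogeneous variety of Picard rank one.

## 1. Introduction

### Main results

Let $X$ be a complex Fano manifold with $-K_X=rH$ and $H$ ample. Its Kuznetsov component is defined by
$$\mathrm D^b(X)=\langle \mathcal Ku(X),\mathcal O_X,\mathcal O_X(H),\dots,\mathcal O_X((r-1)H)\rangle .$$
Bayer, Lahoz, Macrì and Stellari [BLMS] constructed stability conditions on $\mathcal Ku(X)$ for cubic fourfolds and for Fano threefolds of Picard rank one. For some of the threefolds they remove one more exceptional bundle.

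A stability condition is *full numerical* if it has the support property on the whole numerical Grothendieck group.

**Theorem 1.1.** *Let $M$ be a complex rational homogeneous variety of Picard rank one, with ample generator $H$. Let $X\subset M$ be a smooth Fano complete intersection of any dimension and multidegree. Then $\mathcal Ku(X)$ has a full numerical Bridgeland stability condition.*

This is a special case of the following result, which also applies to cyclic covers.

**Theorem 1.2.** *Let $\mathcal V$ and $\mathcal E$ be direct sums of irreducible homogeneous bundles on $M$, with $\mathcal V$ globally generated and $\mathcal E$ ample. Let $X$ be a Fano manifold which is the zero locus of a regular section of the pullback of $\mathcal E$ to $\operatorname{Tot}(\mathcal V)$. Then $\mathcal Ku(X)$, defined by the pullback of $H$, has a full numerical Bridgeland stability condition.*

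### Prior work

After [BLMS], stability conditions were constructed for Gushel–Mukai varieties [PPZ] and for cubic fivefolds [PLi]. Wu [Wu] treated hypersurfaces of degrees $3$, $4$ and $6$, quartic double fivefolds, and intersections of three quadrics.

The closest result is due to Aravena, Liu and Tevelev [ALT], who treat all smooth hypersurfaces in projective space. Their stability conditions are of Gepner type, hence Serre invariant. Serre invariant ones do not exist for complete intersections of unequal degrees [KP]. Li [Li2] proved existence on $\mathrm D^b(X)$ for every smooth projective $X$, and [KLP] constructs t-structures on many semiorthogonal components.

Two questions remain open here. We do not treat arbitrary Fano manifolds, nor the smaller components obtained by removing further exceptional bundles. Some restriction on the exceptional collection is necessary. Krah's surface with a phantom [Kra] is an intersection of four $(1,1)$-divisors in $\mathbb P^2\times\mathbb P^4$. By Orlov's Cayley trick, the phantom is the orthogonal of an exceptional collection on a Fano divisor in $\mathbb P^2\times\mathbb P^4\times\mathbb P^3$.

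### Approach

We construct a stability condition on $\mathrm D^b(X)$ for which the objects $\mathcal O_X(k)[-k]$, $0\le k<r$, are stable of the same phase and can be made massless simultaneously. We then pass to the quotient, as in [BPPW].

To do so, we write $X$ as a *linear* section of a noncompact variety $W$ whose tangent bundle is an extension of globally generated bundles. This uses the positivity of syzygy bundles familiar from the work of Ein and Voisin on hypersurfaces. In characteristic $p\gg0$, we pull back by the Frobenius of $W$ and project to $\mathbb P^N$, where $N=\dim W$. The resulting functor is almost exact, in analogy with the Mehta–Ramanathan theorem that Frobenius preserves semistability on homogeneous spaces.

On $\mathbb P^N$ we need the whole family of stability conditions predicted in [Li1]. We obtain it by extending Y. Liu's product construction [YLi] and descending as in [Li2].

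### Base field

Sections 4–6, and most of Section 7, take place over $k=\overline{\mathbb F}_p$ for large $p$. Proposition 3.3 brings us back to $\mathbb C$. All functors are derived.

## 2. Review on Bridgeland stability

A pre-stability condition $\sigma=(Z,\mathcal P)$ is a slicing with a compatible central charge [Bri]. It is a stability condition if it has the support property. We write $\phi^\pm(F)$ for the extreme phases of $F$ and $m(F)$ for its mass. Mass is subadditive in exact triangles [Ike]. We use three standard facts.

**(2.1)** Call $Z$ *rational* if its image lies in $\frac1d\mathbb Z[i]$ for some $d$. Call $\phi$ a *rational phase* if $\cot\pi\phi\in\mathbb Q\cup\{\infty\}$. If both are rational, then $\mathcal P(\phi,\phi+1]$ is noetherian [AP]. Conversely, a rational stability function on a noetherian heart has Harder–Narasimhan (HN) filtrations [Bri].

**(2.2)** A stability condition deforms uniquely with its central charge, over a ball whose radius depends only on the support constant [Bri]. Along a compact piecewise analytic path, the classes of the HN factors of a fixed object are locally constant outside finitely many points. At those points, adjacent factors merge.

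**(2.3)** Let $Y$ be smooth and projective. Any set of objects of $\mathrm D^b(Y)$ generates an aisle in $\mathrm D_{qc}(Y)$ under sums, extensions and $[1]$. In this way, a bounded t-structure on $\mathrm D^b(Y)$ with heart $\mathcal A$ extends to a t-structure with heart $\operatorname{Ind}\mathcal A$ [AGH, Proposition 2.13]. We denote the extensions by $\widehat{\mathcal P}(>\phi)$ and $\widehat{\mathcal P}(\le\phi)$.

## 3. Inducing stability conditions

### Almost exact functors

Let $X$ and $Y$ be smooth and projective. Let $\Phi\colon \mathrm D_{qc}(X)\to \mathrm D_{qc}(Y)$ be a conservative exact functor which commutes with sums and has a left adjoint $\Psi$. Assume that $F\in\mathrm D^b(X)$ if and only if $\Phi F\in\mathrm D^b(Y)$. Part (a) below is due to Polishchuk [Pol].

**Proposition 3.1.** *Let $\sigma=(Z,\mathcal P)$ be a pre-stability condition on $\mathrm D^b(Y)$ such that $\Phi\Psi\,\mathcal P(>\phi)\subset\mathcal P(>\phi-\delta)$ for all $\phi$.*

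*(a) If $\delta=0$, then $(Z\circ\Phi,\Phi^{-1}\mathcal P)$ is a pre-stability condition.*

*(b) If $Z$ is rational and $0<\delta<\frac1{10}$, there is a pre-stability condition $\tau$ with central charge $Z\circ\Phi$ such that $|\phi^\pm_\tau(F)-\phi^\pm_\sigma(\Phi F)|\le5\delta$ for all $F\neq0$.*

*Proof.* Let $U_\phi$ be the aisle generated by $\Psi\mathcal P(>\phi)$. The hypothesis and adjunction give
$$\Phi(U_\phi)\subset\widehat{\mathcal P}(>\phi-\delta),\qquad U_\phi^\perp=\Phi^{-1}\widehat{\mathcal P}(\le\phi).$$
If $\delta=0$, then $\Phi$ commutes with truncations, which proves (a). For (b), the *range* of $F$ will mean the set of HN phases of $\Phi F$. Write $Z$ for $Z\circ\Phi$, and put $B=\Im Z$.

*Step 1: the aisles restrict to $\mathrm D^b(X)$.* Let $A\to F\to Q$ be the truncation of $F\in\mathrm D^b(X)$ at $U_\phi$. Choose a rational phase $\theta$ near $\phi-\frac12$. For the t-structure $\widehat{\mathcal P}(>\theta)$, the object $\Phi A$ is bounded and lies in degrees $\le0$, while $\Phi Q$ lies in degrees $\ge0$. Thus $H^j(\Phi A)\subset H^j(\Phi F)$ for all $j$. By (2.1) and (2.3), these subobjects lie in $\mathcal P(\theta,\theta+1]$. Hence $A\in\mathrm D^b(X)$.

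If $\Phi F\in\mathcal P(>\phi)$, then $\Phi Q$ is an extension of $\Phi A[1]$ by $\Phi F$, so it lies in $\mathcal P(>\phi)$ and vanishes. The restricted t-structures are therefore bounded.

*Step 2: the heart.* Put $\mathcal A=U_{-1/2}\cap U_{1/2}^\perp$. Its objects have range in $(-\frac12-\delta,\frac12]$. Truncating at $\mp\delta$ gives two implications in $\mathcal A$:

- If all quotients of $F$ have $B\ge0$, then $F\in U_{-\delta}$, so its range is $>-2\delta$.
- If all subobjects of $F$ have $B\le0$, then $F\in U_\delta^\perp$, so its range is $\le\delta$.

In particular, a nonzero object with both properties has $Z(F)\in\mathbb R_{>0}$.

Fix $F\in\mathcal A$. For $A\subset F$ we have $H^0(\Phi A)\subset H^0(\Phi F)$ in $\mathcal P(0,1]$. So $B(A)$ is bounded above and attains a maximum. All quotients of a maximizer have $B\ge0$, so maximizers have $\Re Z\ge0$. Choose a maximizer $A$ with minimal $\Re Z$. Then all nonzero quotients of $A$ have $B>0$, and all subobjects of $F/A$ have $B\le0$.

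These two conditions therefore define a torsion pair $(\mathcal T,\mathcal F)$. Let $\mathcal H=\langle\mathcal F[1],\mathcal T\rangle$. Its aisle lies between $U_\delta$ and $U_{-\delta}$, its objects have range in $(-2\delta,1+\delta]$, and $Z$ is a stability function on it.

If $K\subset F$ in $\mathcal H$ and $B(K)=0$, then $K$ has range in $(1-2\delta,1+\delta]$. Hence $\Phi K$ injects into $H^0(\Phi F)$ in $\mathcal P(\frac12,\frac32]$, and $|Z(K)|\le m(\Phi F)$. As $Z$ is rational, $\mathcal H$ is noetherian. Now (2.1) gives $\tau$.

*Step 3: phases.* Let $F$ be $\tau$-semistable of phase $\phi\in(0,1]$. For $2\delta\le\theta\le1-2\delta$, truncation at $U_\theta$ gives an exact sequence $0\to A\to F\to Q\to0$ in $\mathcal H$. The ranges of $A$ and $Q$ lie in $(\theta-\delta,1+\delta]$ and $(-2\delta,\theta]$. Thus $A=0$ if $\theta\ge\phi+\delta$, and $Q=0$ if $\theta<\phi$. So the range of $F$ is within $5\delta$ of $\phi$.

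For arbitrary $F$, it follows that $\phi^-_\sigma(\Phi F)\ge\phi^-_\tau(F)-5\delta$. Let $A\to F\to Q$ be the triangle defining the last HN factor. Then $\Phi Q$ is an extension of $\Phi A[1]$ by $\Phi F$, and $10\delta<1$. This forces $\phi^-_\sigma(\Phi F)\le\phi^-_\tau(F)+5\delta$. The argument for $\phi^+$ is dual. ∎

### Quotients

**Proposition 3.2.** *Let $(Z,\mathcal P)$ be a rational full numerical stability condition on $\mathrm D^b(X)$, and let $E_1,\dots,E_r$ be an exceptional collection of stable objects of phase $0$. Let $R\colon K_{\rm num}(X)\to\mathbb Q$ vanish on the $E_j$. Suppose that, for some $0<\eta<\frac12$, every other stable object $F$ with phase in $[-\eta,\eta]$ satisfies $R(F)\ge\eta|Z(F)|$.*

*Then $\langle E_1,\dots,E_r\rangle^\perp$ has a full numerical stability condition with central charge $\overline Z=R+i\Im Z$.*

*Proof.* The objects $E_j[1]$ are simple in $\mathcal H=\mathcal P(0,1]$, so their extension closure $\mathcal N$ is a Serre subcategory. The t-structure descends to the Verdier quotient by $\langle E_1,\dots,E_r\rangle$, which is equivalent to the orthogonal. Its heart $\mathcal H/\mathcal N$ is noetherian, and $\overline Z$ is a stability function on it. By (2.1), only the support property remains.

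Let $F\in\mathcal H$ have semistable image. Cut its HN filtration into pieces $F_+$, $F_0$, $F_-$ with phases in $[1-\eta,1]$, $(\eta,1-\eta)$ and $(0,\eta]$. Modulo the $E_j$, their classes have norms at most a constant times $-R(F_+)$, $\Im Z(F)$ and $R(F_-)$, respectively. By semistability, each of these three numbers is at most $|\overline Z(F)|$. ∎

### Lifting to characteristic zero

The next statement is a case of the deformation principle for stability conditions surveyed in [BoMS]. We prove it by Langton's method.

**Proposition 3.3.** *Let $\mathcal X$ be smooth and projective over the Witt vectors of $k$, with fraction field $K$. Let $\mathcal Ku$ denote the orthogonal to a relative exceptional collection of line bundles. Suppose $\mathcal Ku(\mathcal X_k)$ has a rational full numerical stability condition whose central charge is a linear combination of Euler pairings with objects defined on $\mathcal X$. Then $\mathcal Ku(\mathcal X_{\overline K})$ has a full numerical stability condition.*

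*Proof.* Every object over $\overline K$ has a *model* $F$ in the Kuznetsov component over the integers of a finite extension of $K$. Let $i$ be the inclusion of the special fibre, and let $\phi$ be a rational phase.

*Claim.* After changing the model, without enlarging the interval of phases of $i^*F$, the truncation triangle of $i^*F$ at $\phi$ lifts to $F$.

Put $F^0=F$. Given the truncation $A_j\to i^*F^j\to Q_j$, let $F^{j+1}$ be the fibre of $F^j\to i_*Q_j$. There is a triangle $Q_j\to i^*F^{j+1}\to A_j$. Its connecting morphism is a map $H^0(A_j)\to H^1(Q_j)$ in $\mathcal P(\phi,\phi+1]$, with cokernel $H^1(Q_{j+1})$. By noetherianity it vanishes for $j\gg0$. The tower $(i^*F^j)$ is then pro-isomorphic to a constant tower $A_{j_0}$.

Hence $A=\operatorname{holim}F^j$ has reduction $A_{j_0}$. For $G$ perfect, $\operatorname{RHom}(G,A)$ is derived complete with finite-dimensional reduction, so it is perfect. As $\mathcal X$ is projective, $A$ is bounded and coherent. The map $A\to F^{j_0}$ proves the claim.

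By the claim and Nakayama's lemma, the objects having a model with reduction in $\mathcal P(>\phi)$ form the aisle $U_\phi$ of a bounded t-structure. Moreover, every object of $U_a\cap U_b^\perp$ has a model with reduction in $\mathcal P(a,b]$. So $Z$ is a stability function on $U_0\cap U_1^\perp$.

A subobject of $F$ with $\Im Z=0$ lies in the truncation of $F$ at $U_{1/2}$, which bounds its central charge. The heart is therefore noetherian, and (2.1) applies.

A semistable $F$ of phase $\phi$ lies in $U_a\cap U_b^\perp$ for all rational phases $a<\phi\le b$. So it has a model with $m(i^*F)\le2|Z(F)|$. Since $\chi(G,F)=\chi(i^*G,i^*F)$, the full support property follows. ∎

## 4. Products of elliptic curves

Let $C$ be an elliptic curve. Let $P(x_1,\dots,x_N)$ be a complex polynomial of degree at most one in each variable. For $F\in\mathrm D^b(C^N)$, define $P(F)$ linearly in $P$ by sending $\prod_{j\in I}x_j$ to $\chi(F|_{C^I\times0})$. On an external product of line bundles of degrees $x_j$, this gives $P(x_1,\dots,x_N)$. Real and imaginary parts of polynomials are taken coefficientwise.

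Call $P$ *positive* if its multihomogenization has no zero on $(\mathbb{RP}^1)^N$ and, whenever all variables but one are real, its root in the remaining variable lies in the upper half plane. The second condition is preserved along paths satisfying the first. Call a pre-stability condition *invariant* if it is preserved by $\operatorname{Pic}^0(C^N)$.

**Theorem 4.1.** *Let $P$ be positive, and let $\pi\theta$ be an argument of its coefficient of $x_1\cdots x_N$. There is a unique invariant stability condition $\sigma_{P,\theta}$ with central charge $P$ for which skyscraper sheaves are semistable of phase $\theta$. It depends continuously on $(P,\theta)$, and has the following properties.*

*(a) Suppose $P$ has coefficients in $\mathbb Q(i)$, $Q$ has coefficients in $\mathbb Q$, and $P+sQ$ is positive for all $s\ge0$. If $F$ is semistable with $P(F)\in\mathbb R_{>0}$, then $Q(F)\ge0$.*

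*(b) External products of line bundles are semistable. Moreover $\sum_lh^l(F)=O(m(F))$, with a constant depending only on $P$.*

The next two lemmas are versions of [Li2, Lemma 2.3] and of the uniqueness theorem of [LMPSZ].

**Lemma 4.2.** *Let $\sigma$ be invariant, and let $D$ be a fibre of a nonzero homomorphism $f\colon C^N\to C$. If $F\in\mathcal P(\phi)$, then $F\otimes\mathcal O_D\in\mathcal P[\phi,\phi+1]$ and $F(-D)\in\mathcal P[\phi-1,\phi]$.*

*Proof.* The object $F\otimes\mathcal O_D$ is fixed by $f^*\operatorname{Pic}^0(C)$, and so is each of its HN factors $G$. A coherent sheaf on $C$ fixed by $\operatorname{Pic}^0(C)$ is torsion, as one sees from its determinant. Hence $G$ is supported on finitely many fibres, and $G(D)\cong G$.

The first HN factor therefore maps nontrivially to $F$ or $F[1]$, and the last receives a nonzero map from one of them. This proves the first assertion, which implies the second. ∎

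By Proposition 3.1(a), an invariant pre-stability condition restricts to each $C^{N-1}\times y$. Iterating, skyscraper sheaves are semistable.

**Lemma 4.3.** *An invariant pre-stability condition is determined by its central charge and the phases of the skyscraper sheaves.*

*Proof.* Let $\mathcal P$ and $\mathcal P'$ be two such slicings. By induction they agree on the fibres $D$ of the last projection $f$. Take $F\in\mathcal P(\phi)$ and $F'\in\mathcal P'(>\phi+1)$. Lemma 4.2 gives $\operatorname{Hom}^{\le0}(F',F\otimes\mathcal O_D)=0$. Thus all fibres of $f_*\mathcal Hom(F',F)$ lie in positive degrees, and $\operatorname{Hom}(F',F)=0$. By symmetry, the two slicings are at distance at most $1$.

Suppose the first $\mathcal P'$-factor $F'$ of $F$ has phase $\phi'>\phi$, and let $Q$ be the cone of $F'\to F$. Both $F$ and $Q[-1]$ lie in $\mathcal P(<\phi')$. Hence $F'\in\mathcal P[\phi'-1,\phi')$, which contradicts the phase of its central charge. The last factor is treated dually, so $F\in\mathcal P'(\phi)$. ∎

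*Proof of Theorem 4.1.* First let $P$ be rational. By induction on $N$, we construct an invariant pre-stability condition whose heart depends only on $\Im P$ and $\lceil\theta\rceil$. This implies (a): the heart is constant along $P+sQ$, so $P(F)+sQ(F)>0$ for all rational $s\geq0$. The case $N=0$ is clear.

Write $P=P_1x_N+P_0$. Then $P_1$ is positive. Let $\mathcal P$ be the slicing of $\sigma_{P_1,\theta}$. Every $\mathcal P$-semistable $G$ satisfies
$$\Im\big(P_0(G)/P_1(G)\big)<0.\tag{4.1}$$
Indeed, by Lemma 4.3 we may multiply $P$ by an element of $\mathbb Q(i)^\times$ so that $P_1(G)>0$. On the real zeros of $\Im P_1$, the polynomial $-\Im P_0$ has the same sign as $P_1$. Now apply (a) to $Q=-\Im P_0-\epsilon\Re P_1$ for small $\epsilon>0$.

*Step 1: constant t-structures.* Let $q\colon C^N\to C^{N-1}$ be the projection, and let $F(l)$ be the twist by $l$ times the origin of the last factor. For a rational phase $\phi$, the condition "$q_*F(l)\in\mathcal P(>\phi)$ for $l\gg0$" defines the aisle $U_\phi$ of a bounded t-structure. Its coaisle is defined likewise, and its heart is noetherian and preserved by $\operatorname{Pic}(C)$ [AP], [Pol, Theorem 3.3.6]. Let $\mathcal A$ be the heart for $\phi=0$.

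For $F$ in any of these hearts, the kernels of $F\to F(y)$, for $y\in C$, are independent subobjects. So almost all of them vanish, and restriction to a general fibre $F\mapsto F_y$ commutes with any given truncation. Call $F$ *torsion* if its general fibre vanishes. If $0\neq F\in\mathcal A$ is torsion, then $P(F)=P_1(q_*F(l))$ has phase in $(0,1]$.

For $F\in\mathcal A$, the HN phases $\theta_1<\dots<\theta_e$ of $F_y$ are the same for almost all $y$. To see this, cut $F$ at a finite set of rational phases that maximizes the number of non-torsion pieces. This number is bounded because $\Im P_1$ is discrete. Cutting such a piece once more, at the phase of the central charge of its fibre, shows that its general fibre is semistable.

Now cut $F$ at $\theta_1,\dots,\theta_e$. We obtain a torsion subobject and pieces $F_j$ with general fibre in $\mathcal P(\theta_j)$ and with $q_*F_j(l)\in\mathcal P(0,\theta_j]$. By (4.1),
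$$\Im\big(e^{-i\pi\theta_j}P(F_j)\big)<0.\tag{4.2}$$

*Step 2: tilting.* Put $a(F)=\Im P_1(F_y)\ge0$ and $B=\Im P$. If $a(F)=0$, then (4.2) gives $B(F)\ge0$, with equality only for torsion objects of phase $1$.

Let $\mathcal T\subset\mathcal A$ consist of the objects all of whose quotients with $a>0$ have $B>0$. It is closed under quotients and extensions, so it is a torsion class. Put $\mathcal F=\mathcal T^\perp$. Every nonzero $F\in\mathcal F$ has $a(F)>0$, and induction on $a(F)$ gives $B(F)\le0$.

For such an $F$, the torsion subobject vanishes and $\theta_e<1$. Since $\sum_{j\ge l}B(F_j)\le0$ for all $l$, Abel summation in (4.2) gives
$$\Re P(F)>\sum_j\cot(\pi\theta_j)B(F_j)\ge\cot(\pi\theta_1)B(F).\tag{4.3}$$
Hence $P$ is a stability function on $\mathcal H=\langle\mathcal F[1],\mathcal T\rangle$. This heart is invariant, and it depends only on $\Im P$ and $\lceil\theta\rceil$.

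To see that $\mathcal H$ is noetherian, it suffices to consider an increasing chain $K_j\subset G$ with $B(K_j)=0$. The objects $H^{-1}(K_j)$ and the images of $H^0(K_j)$ in $H^0(G)$ stabilize. After dividing by one of the $K_j$, we may thus assume that each $K_j$ is torsion and that
$$0\to H^{-1}(G)\to H^{-1}(G/K_j)\to K_j\to0$$
is exact in $\mathcal A$. The middle terms lie in $\mathcal F$ and have the same general fibre and the same value of $B$. So (4.3) bounds $|P(K_j)|$, and the chain stops.

By (2.1) we obtain a pre-stability condition. Skyscraper sheaves have phase $\theta$, since pushforward from a fibre sends $\mathcal P(0,1]$ into $\mathcal T$. This completes the induction.

*Step 3: support and continuity.* Let $F$ be semistable, and rescale so that $P(F)>0$. Apply (a) to $\Re P\pm Q$, where $Q$ is real and $|Q|<|P|$ on $(\mathbb{RP}^1)^N$. This gives $|Q(F)|\le P(F)$, which is the support property with a locally uniform constant. The deformations provided by (2.2) remain invariant. By Lemma 4.3 they glue to a continuous family over all $(P,\theta)$.

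*Step 4: proof of (b).* By Lemma 4.3, translations preserve $\sigma_{P,\theta}$. Hence the Fourier–Mukai transform, like tensoring by an external product of line bundles, preserves our family. These functors act on $P$ through $\mathrm{SL}_2(\mathbb Z)^N$. Since $\mathrm{SL}_2(\mathbb R)^N$ is connected, each of them changes masses by a factor bounded in terms of $P$.

The line bundles in (b) are images of skyscraper sheaves under these functors, so they are semistable. The Koszul resolution of the origin gives $m(F\otimes\mathcal O_0)=O(m(F))$. Applied to the Fourier–Mukai transform of $F$, this bounds $\sum_l h^l(F)$. ∎

## 5. Projective space

From now on $p>N+1$. *Implied constants never depend on $p$ or on the object.* For a polynomial $f$ of degree at most $N$, define $f(G)$ additively in $G\in\mathrm D^b(\mathbb P^N)$ by
$$f(\mathcal O(t))=p^Nf(t/p).$$

An *admissible pair* $(Z,\psi)$ consists of a polynomial $Z$ of degree $N$ with all roots in the open upper half plane, and a continuous function $\psi$ on $\mathbb R$ with $Z(x)\in\mathbb R_{>0}e^{i\pi\psi(x)}$. The function $\psi$ is increasing, with total variation $N$. For each $\phi$, the polynomial $\Im(e^{-i\pi\phi}Z)$ has $N$ simple roots in $\mathbb{RP}^1$.

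**Theorem 5.1.** *There is a continuous family of stability conditions $(Z,\mathcal P_\psi)$ on $\mathrm D^b(\mathbb P^N)$, indexed by admissible pairs, with the following properties.*

*(a) The sheaf $\mathcal O(t)$ is semistable of phase $\psi(t/p)$. The phases of $G(t)$ for $\psi$ are those of $G$ for $\psi(\cdot+t/p)$.*

*(b) If $G$ is semistable of phase $\phi$, there are weights $w_t\ge0$, indexed by the roots of $\Im(e^{-i\pi\phi}Z)$, such that for all $f$*
$$f(G)=e^{i\pi\phi}\sum_tw_t\,\frac{f}{Z}(t).$$

*(c) If $\psi\le\psi_1$, then $\mathcal P_\psi(>\phi)\subset\mathcal P_{\psi_1}(>\phi)$ for all $\phi$.*

*(d) If $t=O(p)$, then $\sum_lh^l(G(t))=O(m(G))$.*

In (b) we have $\sum w_t=m(G)$. So along a path of admissible pairs,
$$\tfrac{d}{ds}\log Z_s(G)=\sum_t\frac{w_t}{m(G)}\,\frac{\dot Z_s}{Z_s}(t).\tag{5.1}$$

*Proof.* Let $\nu\colon C^N\to\operatorname{Sym}^N\mathbb P^1=\mathbb P^N$ be the quotient by $\Gamma=\{\pm1\}^N\rtimes S_N$. Let $P$ be the symmetric multi-affine polynomial with diagonal $p^NZ(x/2p)$. By the Grace–Walsh–Szegő theorem it has no zeros in the product of closed lower half planes, including infinity. So $P$ is positive. The stability condition $\sigma_{P,\psi(+\infty)}$ is $\Gamma$-invariant by uniqueness.

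As in [Li2], $\nu^*\nu_*F$ has a filtration with factors $\gamma^*F(-D_\gamma)$, where $\gamma\in\Gamma$ and $D_\gamma$ is a sum of fibres of homomorphisms to $C$. Indeed, the fibre product $\{\nu(x)=\nu(z)\}$ is flat over the divisor $\sum_{j,\pm}\{z_1=\pm x_j\}$. Filter the structure sheaf of this divisor by its components, and repeat with $z_2,\dots,z_N$.

By Lemma 4.2, $\nu^*\nu_*$ preserves $\mathcal P(\le\phi)$. Its left adjoint therefore preserves $\mathcal P(>\phi)$, and Proposition 3.1(a) applies to $\nu^*$. This gives the family.

(a) The second assertion follows from uniqueness, and semistability from Theorem 4.1(b). The phase of $\mathcal O(t)$ differs from $\psi(t/p)$ by an even integer independent of $\psi$. Morphisms to and from points place this phase in $[\psi(+\infty)-N,\psi(+\infty)]$. Moving all roots of $Z$ far to the left, and then far to the right, shows that the integer is zero.

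(b) By openness of stability, we may assume that $Z$ is rational and $\phi=0$. The functional $f\mapsto f(G)$ kills $\Im Z$, so it has the stated form with real $w_t$. Let $Q$ be a rational polynomial with $Q/Z>0$ at the roots of $\Im Z$. For $s\geq0$, the polynomial $Z+sQ$ has no zero on $\mathbb{RP}^1$, so its roots stay in the upper half plane. Theorem 4.1(a) gives $Q(G)\ge0$. Hence all $w_t\ge0$.

(c) We may assume that $\phi=0$ and $\inf(\psi_1-\psi)>0$. Extend $\psi$ to the universal cover of $\mathbb{RP}^1$. The points where it takes integer values form a periodic increasing sequence. Every such sequence occurs, and the polynomials $Z$ giving a fixed sequence form a convex cone. Interpolating the two sequences linearly thus gives a path $\psi_s$ from $\psi$ to $\psi_1$ with $\dot\psi_s>0$ wherever $\psi_s\in\mathbb Z$. By (5.1), no HN factor can reach phase $0$ from above along this path.

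(d) For $Z=(x-(t+i)/p)^N$, this is Theorem 4.1(b) for one fixed $P$, since $\mathcal O$ is a summand of $\nu_*\mathcal O$. Moving the root up to $t/p+i$ does not decrease masses, by (5.1). Passing from there to the given $Z$ changes them by a bounded factor. ∎

### Equally spaced roots

Fix integers $c\ge0$ and $1\le r<n$ with $N=n+c$. Put
$$t_k=k\quad(-c\le k<r),\qquad t_k=k+\tfrac12\quad(r\le k<n).$$
Let $b=\pm\prod(x-t_k)$ and $Z=b'+ib$. The roots of $Z$ solve $\sum(x-t_k)^{-1}=-i$, so they lie in the upper half plane. Choose the sign and $\psi$ so that $\psi(t_k)=k$, and write $\mathcal P=\mathcal P_\psi$. We have
$$\psi(x+1)\le\psi(x)+1.\tag{5.2}$$
This is clear unless $(x,x+1)$ contains a root of $b$. In that case it follows from $\cot\pi\psi=b'/b$, because every term on the right of
$$\frac{b'}b(x+1)-\frac{b'}b(x)=\frac1{x+1-t_{-c}}+\frac1{t_{n-1}-x}+\sum_k\Big(\frac1{x+1-t_{k+1}}-\frac1{x-t_k}\Big)$$
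is nonnegative.

By Theorem 5.1, tensoring with $\mathcal O(1)$ or $\mathcal O(-p)[1]$ therefore preserves $\mathcal P(>\phi)$. Also, $\psi(j)-j$ is nonincreasing on the integers. It is positive for $j<-c$, zero for $-c\le j<r$, and negative for $j\ge r$.

For $G\in\mathcal P[-\epsilon,\epsilon]$, summing Theorem 5.1(b) over the HN factors gives
$$f(G)=\sum_kw_k\frac fZ(t_k)+O(\epsilon\, m(G)\|f\|),\qquad w_k\ge0,\quad\sum_kw_k=m(G).\tag{5.3}$$
Let $R$ be a rational polynomial of degree at most $N$ with $R(t_k)=0$ for $k<r$ and $R(t_k)=Z(t_k)$ for $k\ge r$. Then $R(G)=\sum_{k\ge r}w_k+O(\epsilon\, m(G))$.

### Cohomology of almost extremal objects

In this subsection $p\gg0$. We first show that an object with essentially one weight has the cohomology of $\mathcal O(kp)[-k]$.

**Lemma 5.2.** *Let $-c\le k<r$, and let $G\in\mathcal P[-\epsilon,\epsilon]$ satisfy $w_k\ge(1-\epsilon)m(G)$. Let $t=O(p)$ with $|k+t/p|\ge\frac14$. Put $l_0=k$ if $k+t/p>0$, and $l_0=k+N$ otherwise. Then*
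$$h^l(G(t))=O(\epsilon\,m(G))\quad(l\ne l_0),\qquad m(G)=O\big(h^{l_0}(G(t))+\epsilon\,m(G)\big).$$

*Proof.* We measure all quantities in units of $m(G)$. Fix a path $(Z_s,\psi_s)$, $s\in[0,1]$, starting at $(Z,\psi)$, with $Z_s(k)$ constant. Let $G_i$ be the HN factors of $G$ at time $s$, with phases $\phi_i$ and masses $m_i$. Put $S(s)=\sum m_i|\phi_i|$. By (2.2), $S$ is continuous and piecewise differentiable. We claim that $S(1)=O(\epsilon)$.

Let $d_i$ be the distance from the functional $f\mapsto f(G_i)$ to the line spanned by $f\mapsto f(k)$. Choose bounded real polynomials $Q_s$ with $Q_s(k)=0$ and $Q_s/Z_s=1$ at the other roots of $\Im Z_s$. Theorem 5.1(b) gives
$$d_i\le C_1Q_s(G_i)+C_2m_i|\phi_i|$$
for constants $C_1,C_2$. Since $Q_s(G)=O(\epsilon)$, we get $\sum d_i=O(\epsilon+S)$. As $\dot Z_s(k)=0$, we have $m_i\dot\phi_i=O(d_i)$. Also $\dot m_i=O(m_i)$. Thus $\dot S=O(\epsilon+S)$, and Grönwall's inequality proves the claim.

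At time $1$, the factors with $|\phi_i|\ge\frac14$ have total mass $O(\epsilon)$. By Theorem 5.1(d), their total cohomology is $O(\epsilon)$. Put $u=-t/p$. For any other factor, $H^l(G_i(t))\ne0$ implies, by Theorem 5.1(a) and Serre duality,
$$\psi_1(u)-\tfrac14<l<\psi_1(u)+N+\tfrac14 .$$
Take $Z_1$ proportional to $(x-z)^N$. For $z$ far away, $\psi_1(u)$ is close to $k$. For $z$ close to $k\pm\frac18$, on the side of $u$, it is close to $k\pm N$. Together these two choices exclude every $l\ne l_0$.

Finally, $\chi(G(t))=f(G)$ for $f(x)=p^{-N}\binom{px+t+N}N$. This polynomial is bounded, and $|f(k)|$ is bounded below. The last assertion follows from (5.3). ∎

**Proposition 5.3.** *Let $G\in\mathcal P[-\epsilon,\epsilon]$ satisfy $R(G)\le\epsilon\,m(G)$, and let $-c\le j<r$. Put $w_{-c-1}=0$. Then*
$$\begin{aligned}w_j&=O\big(h^j(G(t))+w_{j+1}+\sqrt\epsilon\,m(G)\big)&&\text{if }|t/p+j-\tfrac12|\le\tfrac14,\\ w_j&=O\big(h^{N+j}(G(t))+w_{j-1}+\sqrt\epsilon\,m(G)\big)&&\text{if }|t/p+j+\tfrac12|\le\tfrac14.\end{aligned}$$

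*Proof.* We may assume $\epsilon$ is small, and again use $m(G)$ as the unit. We deform the stability condition so that $G$ breaks into pieces to which Lemma 5.2 applies.

Write $*=n-1$, and put $\lambda_k=1/(t_*-t_k)$ for $k\ne*$. Choose a path $Z_s=Z+sY$ with $\dot\psi_0(t_k)=\lambda_k$ for $k\ne*$. For $0\le s\le\sqrt\epsilon$, the HN factors $G_i$ of $G$ have phases $\phi_i=O(\sqrt\epsilon)$. Let $m_i$ be their masses and $w_{ik}$ their weights. Put $b_i=\Im(e^{-i\pi\phi_i}Z_s)$, and let $u_i$ be its root near $t_*$. Set
$$\Theta_i=\frac{b_i}{x-u_i}(G_i)=\pi\psi_s'(u_i)\,w_{i*}\ge0,\qquad\Theta=\sum_i\Theta_i.$$
The function $\Theta$ is continuous and piecewise differentiable. Since $*\ge r$, we have $\Theta(0)=O(\epsilon)$.

At a root of $b_i$ we have $\dot b_i=\pi(\dot\psi_s-\dot\phi_i)e^{-i\pi\phi_i}Z_s$. Hence Theorem 5.1(b) and (5.1) give, up to errors $O(w_{i*}+\sqrt\epsilon\,m_i)$,
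$$\dot\Theta_i=-\pi\sum_{k\ne*}w_{ik}(\lambda_k-\dot\phi_i)\lambda_k,\qquad\sum_{k\ne*}w_{ik}(\lambda_k-\dot\phi_i)=0.$$
So $\dot\Theta_i=-\pi\sum_{k\neq *} w_{ik}(\lambda_k-\dot\phi_i)^2$, up to the same error. The $\lambda_k$ are distinct. Therefore, for some constant $C_3>0$,
$$\dot\Theta\le-C_3D+O(\Theta+\sqrt\epsilon),\qquad D=\sum_i\big(m_i-\max_kw_{ik}\big).$$
Integrating over $[0,\sqrt\epsilon]$ and using $\Theta\ge0$, we find a time $s$ with $D=O(\sqrt\epsilon)$.

At this time, let $k(i)$ be the index of the largest weight of $G_i$. Comparing classes gives $\sum_{k(i)=k}m_i=w_k+O(\sqrt\epsilon)$. In particular, the factors with $k(i)\ge r$ have total cohomology $O(\sqrt\epsilon)$. Each of the others satisfies the hypothesis of Lemma 5.2 for some $\epsilon_i$, where $\sum\epsilon_im_i=O(\sqrt\epsilon)$. We now use
$$h^l(G(t))\ge\sum_i\big(h^l-h^{l-1}-h^{l+1}\big)(G_i(t)).$$

In the first case, $G_i$ contributes in degree $k(i)$ if $k(i)\ge j$, and otherwise in degree $N+k(i)\ge n>j+1$. In the second case, it contributes in degree $N+k(i)$ if $k(i)\le j$, and otherwise in degree $k(i)<N+j-1$. Taking $l=j$ and $l=N+j$, respectively, gives the two estimates. ∎

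## 6. Frobenius on homogeneous varieties

On a scheme with a globally generated line bundle $\mathcal O(1)$, let $\mathcal L_a\subset\mathrm D_{qc}$ be generated under sums and extensions by the objects $\mathcal O(j)[k]$ with $k\ge0$ and $j\ge-ak$. It is closed under tensor products and direct summands. Put $\mathcal L=\mathcal L_1$. By the Koszul complex, $\mathcal L$ is the aisle generated by the objects $\mathcal O(-k)[k]$, $k\ge0$.

Let $\mathrm{Fr}$ be the absolute Frobenius of a smooth variety. The left adjoint of $\mathrm{Fr}^*$ is $\mathrm{Fr}_!=\mathrm{Fr}_*(\omega^{1-p}\otimes-)$. For a vector bundle $A$ we have $\mathrm{Fr}_!A=(\mathrm{Fr}_*A^\vee)^\vee$.

Write $M=\mathsf G/\mathsf P$ with $\mathsf G$ simple and simply connected. Let $\alpha$ be the simple root defining $\mathsf P$, let $\mathsf L$ be the Levi factor, and put $d(\gamma)=\langle\gamma,\alpha^\vee\rangle$. We regard the five-dimensional quadric as homogeneous under $\mathrm{Spin}_7$. Then $|d(\beta)|\le2$ for every root $\beta$.

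For an $\mathsf L$-dominant weight $\gamma$, let $\nabla(\gamma)$ be the induced $\mathsf L$-module and $E_\gamma$ the associated bundle. Thus $E_\gamma$ is the pushforward of a line bundle on the full flag variety. We use two classical results.

**(6.1)** If $\gamma$ is dominant and $a\ge1$, then $E_\gamma$ has a resolution whose $i$-th term is a sum of copies of $\mathcal O(-ai)$. This holds in every characteristic. It follows from the Koszul property of the multigraded section rings of semiample line bundles on flag varieties [BK, §3.5]: in the ring for $\gamma$ and $\mathcal O(a)$, the part of degree one in $\gamma$ has a linear resolution over the part of degree zero.

**(6.2)** The bundle $\mathrm{Fr}_*E_{(p-1)\rho}$ is trivial (Andersen, Haboush; see [Jan, II.3]).

By the projection formula, these give
$$\mathrm{Fr}_*(E_{(p-1)\rho}\otimes E_\gamma)\in\mathcal L\qquad\text{for $\gamma$ dominant}.\tag{6.3}$$
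Note also that a vector bundle on $M$ is a direct summand of any partial resolution of length at least $\dim M$.

**Proposition 6.1.** *For $p\gg0$ and $0\le x<p$, we have $\mathrm{Fr}_!\big(\mathcal L\otimes\mathcal O_M(-x)\big)\subset\mathcal L$.*

*Proof.* It suffices to show that $\mathrm{Fr}_!\mathcal O(-x)\in\mathcal L$ for all $0\le x<p$. Indeed, write $x+k=ap+x'$ with $0\le x'<p$. Then $a\le k$, and $\mathrm{Fr}_!\mathcal O(-x-k)=\mathrm{Fr}_!\mathcal O(-x')\otimes\mathcal O(-a)$.

Let $w_0$ be the longest element of the Weyl group of $\mathsf L$. The character $\kappa=(p-1)(\rho+w_0\rho)$ corresponds to $\omega_M^{1-p}$. Let $\mathsf L_1$ be the Frobenius kernel. The Steinberg module $\mathrm{St}=\nabla((p-1)\rho)$ is simple, and projective over $\mathsf L_1$. We will resolve $\kappa$ by summands of modules $\mathrm{St}\otimes Q$.

Only the first $\dim M+1$ terms are needed, so all modules below have weights of size $O(p)$. We use two facts from [Jan, I.9 and II.5–6].

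- The weights of $H^i(\mathsf L_1,Q)$ occur in $\bigoplus_{a+2e=i}\Lambda^a\mathfrak l^*\otimes (S^e\mathfrak l^*)^{(1)}\otimes Q$.
- For $p\gg0$, modules with bounded weights have no higher $\mathsf L$-cohomology.

It follows that $H^i(\mathsf L,Q)=H^i(\mathsf L_1,Q)^{\mathsf L}$ for all the modules and degrees that we use. In particular, $\mathrm{St}\otimes Q$ is projective relative to these modules, so tensoring with $\mathrm{St}$ splits exact sequences. Hence $\mathrm{St}\otimes Q$ is a summand of a sum of modules $\mathrm{St}\otimes\nabla(\gamma)$, where each $\gamma$ is a weight of $Q$.

Write a simple module as $S=L(\lambda)\otimes S_1^{(1)}$ with $\lambda$ restricted. Since $\mathrm{St}$ is a composition factor of $L((p-1)\rho-\lambda)\otimes L(\lambda)$, there is a surjection
$$\mathrm{St}\otimes Q_S\to S,\qquad Q_S=L((p-1)\rho-\lambda)^*\otimes S_1^{(1)}.$$
Taking projective covers, we obtain a minimal partial resolution $P_\bullet\to\kappa$. Here $P_i$ is a summand of a sum of modules $\mathrm{St}\otimes Q_S$ with $\operatorname{Ext}^i_{\mathsf L}(\kappa,S)\ne0$.

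For such an $S$, the dual of $S_1^{(1)}$ embeds in $H^i(\mathsf L_1,L(\lambda)\otimes\kappa^{-1})$. On the weights of a simple $\mathsf L$-module, $d$ is largest at the lowest weight. So every weight of $S_1^{(1)}$ satisfies $d\ge d(\kappa)-d(w_0\lambda)-pi$. Consequently every weight $\gamma$ of $Q_S$ satisfies
$$d(\gamma)\ge d(\kappa)-d\big((p-1)w_0\rho\big)-pi=p-1-pi.$$

Thus the bundle associated with $P_i$, twisted by $\mathcal O(pi-x)$, is a summand of a sum of bundles $E_{(p-1)\rho}\otimes E_\gamma$ with $\gamma$ dominant. By (6.3), $\mathrm{Fr}_*(P_i(-x))[i]\in\mathcal L$. Hence $\mathrm{Fr}_*(\omega_M^{1-p}(-x))\in\mathcal L$. ∎

### Affine bundles

Let $\overline S{}^\bullet A$ be the quotient of the symmetric algebra of a bundle $A$ by the $p$-th powers. The Koszul complex gives a resolution
$$\cdots\to S^{k-2p}A\otimes\mathrm{Fr}^*\Lambda^2A\to S^{k-p}A\otimes\mathrm{Fr}^*A\to S^kA\to\overline S{}^kA\to0.\tag{6.4}$$

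Say that $A$ has *type $e$* if there is an exact sequence $0\to A'\to\mathcal O^{\oplus a}\to A\to0$ with $A'(e)\in\mathcal L$. For large $p$, the tangent bundle $T_M$ has type $2$. Indeed, the kernel of $\mathfrak g\otimes\mathcal O\to T_M$ is filtered by bundles $E_\beta$ with $\beta$ a root or zero, and (6.1) applies to each $E_\beta(2)$.

**Proposition 6.2.** *Let $W\to M$ be a tower of torsors under pullbacks of bundles of type $1$. Assume that $p$ is large in terms of $M$ and the ranks involved. Then:*

*(a) $\overline S{}^kT_W\in\mathcal L_p$ for all $k$;*

*(b) $\mathrm{Fr}_!\mathcal O_W(-x)\in\mathcal L$ for $0\le x<p$.*

*Proof.* Let $A$ have type $e\le2$. Since $p$ is large, exterior powers of $A$ and $A'$ are summands of tensor powers. Hence $\Lambda^jA[j]$ and $\Lambda^jA'(ej)$ lie in $\mathcal L$. The bundle $S^kA$ has a Koszul resolution whose $j$-th term is a sum of copies of $\Lambda^jA'$. So $S^kA\in\mathcal L_e$. By (6.4), $\overline S{}^kA$ is an iterated extension of objects of $\mathcal L_e\otimes\mathrm{Fr}^*\mathcal L\subset\mathcal L_p$.

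The bundle $T_W$ is filtered by $T_M$ and the bundles $A_j$ of the tower. So $\overline S{}^kT_W$ is filtered by tensor products of their truncated powers, which proves (a).

For (b), filter functions on each torsor by their degree along the fibres. This shows that $\mathrm{Fr}_!\mathcal O_W(-x)$ is filtered by pullbacks of the bundles $\mathrm{Fr}_!\big(\bigotimes_j\overline S{}^{k_j}A_j\otimes\mathcal O_M(-x)\big)$. These lie in $\mathcal L$, by the first paragraph with $e=1$, the projection formula and Proposition 6.1. ∎

## 7. Proof of Theorem 1.2

Put $n=\dim X$. If $r\ge n$, then $X$ is a projective space or a quadric, by the Kobayashi–Ochiai theorem. In that case $\mathcal Ku(X)$ is generated by at most two completely orthogonal exceptional objects, and the theorem is clear. So assume $r<n$.

### Linearizing the equations

The bundle $\mathcal E(-1)$ is a sum of bundles $E_\gamma$ with $\gamma$ dominant. By (6.1) there is an exact sequence
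$$0\to\mathcal K\to\mathcal O(1)^{\oplus c}\to\mathcal E\to0$$
in which $\mathcal K$, like $\mathcal V$, has a linear resolution. Both therefore have type $1$.

Over $\operatorname{Tot}(\mathcal V)$, let $W\subset\operatorname{Tot}(\mathcal O(1)^{\oplus c})$ be the preimage of the section defining $X$. It is a $\mathcal K$-torsor, smooth of dimension $N=n+c$, with $\omega_W=\mathcal O(-r-c)$. The tautological sections $y_1,\dots,y_c$ of $\mathcal O_W(1)$ cut out $X$.

Add $n+1$ sections of $\mathcal O_M(1)$ without common zeros on $X$. We obtain a quasi-finite map from a neighbourhood of $X$ in $W$ to $\mathbb P^N$. By Zariski's main theorem, it extends to a finite map $g\colon\overline W\to\mathbb P^N$ with $\overline W$ integral. The preimage of $\mathbb P^n=\{y=0\}$ is connected [Laz, §3.3], so it equals $X$. In particular, $\mathcal B=g_*\mathcal O_{\overline W}$ is locally free near $\mathbb P^n$.

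Spread out these data over a finitely generated ring $A\subset\mathbb C$, smooth over $\mathbb Z$. Include sufficiently long truncations of the linear resolutions, and finite resolutions of $\mathcal B$ and of its dual sheaf by sums of line bundles. We may assume that $\mathcal O_X,\dots,\mathcal O_X(r-1)$ is exceptional on every fibre.

Now pass to the fibre over a point $A\to k=\overline{\mathbb F}_p$. The symbol $o(1)$ refers to $p\to\infty$. We use $Z$, $\psi$, $b$, $R$ and $\mathcal P$ from Section 5.

### A stability condition on $\mathrm D^b(X)$

Put $X_p=\{y_1^p=\dots=y_c^p=0\}\subset W$. The Frobenius of $W$ restricts to a finite flat map $\mathrm{Fr}\colon X_p\to X$ of degree $p^N$. Set
$$\Phi=g_*\mathrm{Fr}^*\colon\mathrm D_{qc}(X)\to\mathrm D_{qc}(\mathbb P^N),\qquad O_k=\mathcal O_X(k)[-k].$$
The functor $\Phi$ satisfies the assumptions of Section 3, with left adjoint $\Psi=\mathrm{Fr}_!\,g^*$.

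**Lemma 7.1.** *(a) For all $\phi$, $\Phi\Psi\,\mathcal P(>\phi)\subset\mathcal P(>\phi-o(1))$.*

*(b) Fix an admissible pair $(Z_1,\psi_1)$. Uniformly in $k$, the phases of $\Phi O_k$ for $\psi_1$ lie within $o(1)$ of the interval spanned by the numbers $\psi_1(j)-j$, $k-c\le j\le k$.*

*(c) If $F\ne0$, then $p^N=O(m(\Phi F))$.*

*Proof.* By Theorem 5.1(a,c), a bounded twist moves phases by $O(1/p)$. So tensoring with $\mathcal B$ lowers phases by at most $o(1)$.

(a) Filter the structure sheaf of $X_p\times_XX_p$ by the powers of the ideal of the diagonal. This shows that $\mathrm{Fr}^*\mathrm{Fr}_!F$ has a filtration with factors $F\otimes\overline S{}^kT_W$. Hence $\Phi\Psi G$ is filtered by the objects $G\otimes g_*(\overline S{}^kT_W|_{X_p})$.

The sheaf $g_*\mathcal O_{X_p}$ is the tensor product of $\mathcal B$ with the Koszul complex of the $y_j^p$, and that complex lies in $\mathcal L_p$. By Proposition 6.2(a), $\Phi\Psi G$ therefore lies in the aisle generated by $G\otimes\mathcal B\otimes\mathcal L_p$. By (5.2), tensoring with $\mathcal L_p$ preserves $\widehat{\mathcal P}(>\phi)$.

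(b) The object $\Phi O_k$ is the tensor product of $\mathcal B$ with an iterated extension of the objects $\mathcal O(jp)[-j]$, $k-c\le j\le k$. This gives the lower bound. That extension is supported on $\mathbb P^n$, so we may replace $\mathcal B$ by the derived dual of its dual sheaf. This gives the upper bound.

(c) Let $T\subset X$ be a fibre of $g$ meeting the support of $F$. The total cohomology of $\Phi(F\otimes\mathcal O_T)$ has dimension at least $p^N$. This object is built from $2^n$ shifted twists $\Phi F(-jp)$ with $0\le j\le n$. Apply Theorem 5.1(d). ∎

For $0\le k<r$, the functionals $f\mapsto p^{-N}f(\Phi O_k)$ converge to
$$f\longmapsto\deg(g)\sum_{a=0}^c(-1)^{k-a}\binom ca f(k-a).$$
These limits are linearly independent, and they kill $b$ and $R$. So there are rational polynomials $\tilde b=b+o(1)$ and $\tilde R=R+o(1)$ which vanish on $\Phi O_0,\dots,\Phi O_{r-1}$.

Put $\tilde Z=b'+i\tilde b$. Its slicing is at distance $o(1)$ from $\mathcal P$. Proposition 3.1(b) now gives a pre-stability condition $\tau$ on $\mathrm D^b(X)$ with central charge $\tilde Z\circ\Phi$ and
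$$\phi^\pm_\tau(F)=\phi^\pm(\Phi F)+o(1).\tag{7.1}$$

It is a full numerical stability condition, by the argument of [Che]. Indeed, the objects $\Psi\mathcal O(t)$ split-generate $\mathrm D^b(X)$, since $\Phi$ is conservative. So for each $G$, Theorem 5.1(d) bounds $|\chi(G,F)|$ by a multiple of $m(\Phi F)$. For $\tau$-semistable $F$, this mass is at most $2|\tilde Z(\Phi F)|$.

### The line bundles

**Lemma 7.2.** *There is $\eta>0$ such that, for $p\gg0$, we have $\phi_\tau^-(O_k)>\eta$ for all $k<0$ and $\phi^+_\tau(O_k)<-\eta$ for all $k\ge r$.*

*Proof.* Let $k<0$ and $J=\{-c,\dots,-1\}$. Fix a small perturbation $(Z_1,\psi_1)$ of $(Z,\psi)$ with $\psi_1(t_j)=j$ for $j\in J$ and $\psi_1(t_j)<j$ for $j\notin J$. We may assume that $|\psi_1-\psi|<\frac18$, and that $\psi_1(j)\ge j$ for all integers $j<0$. By Lemma 7.1(b), $\Phi O_k$ has phases $\ge-o(1)$ for both $\psi$ and $\psi_1$.

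Let $F\to O_k\to Q$ be the triangle defining the last $\tau$-HN factor, and suppose $Q$ has phase at most $\eta$. Then $G=\Phi Q$ is an extension of $\Phi F[1]$ by $\Phi O_k$. So its phases for $\psi_1$ lie in $[-o(1),\frac12]$, and $\Im Z_1(G)\ge-o(1)m(G)$. By (5.3),
$$w_j=O(\eta+o(1))\,m(G)\qquad\text{for }j\notin J.$$

As $G$ is supported in codimension at least $c$, we have $f(G)=0$ whenever $\deg f<c$. Since $|J|=c$, Lagrange interpolation gives the same bound for $j\in J$. For small $\eta$ this contradicts $\sum w_j=m(G)$.

For $k\ge r$, argue dually with the first HN factor. Take $J=\{r-c,\dots,r-1\}$, and choose $\psi_1(t_j)>j$ for $j\notin J$. ∎

**Proposition 7.3.** *There is $\epsilon>0$ with the following property for $p\gg0$. Let $F\ne0$ satisfy $\Phi F\in\mathcal P[-\epsilon,\epsilon]$ and $R(\Phi F)\le\epsilon\,m(\Phi F)$. Then there are nonzero morphisms $O_k\to F$ and $F\to O_l$ with $0\le k,l<r$.*

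*Proof.* Put $G=\Phi F$, $x=(p-1)/2$ and $V=\mathrm{Fr}_!\mathcal O_W(-x)|_X$. By Proposition 6.2(b), $V\in\mathcal L$. Take $\epsilon<\eta/2$.

Suppose $\operatorname{Hom}(O_k,F)=0$ for $0\le k<r$. By (7.1) and Lemmas 7.1(b) and 7.2, $\operatorname{Hom}^{\le0}(O_k,F)=0$ for every $k<r$. The object $V\otimes O_j$ lies in the aisle generated by the $O_k$ with $k\le j$. Hence
$$H^j(G(x-jp))=\operatorname{Hom}(V\otimes O_j,F)=0\qquad(j<r).$$
The first estimate of Proposition 5.3 and descending induction give $w_j=O(\sqrt\epsilon\,m(G))$ for all $j$. This is impossible for small $\epsilon$.

Suppose instead that $\operatorname{Hom}(F,O_l)=0$ for $0\le l<r$. Then $\operatorname{Hom}^{\le0}(F,O_l)=0$ for every $l\ge0$. Since $\omega_{X_p}=\mathcal O(cp-r-c)$, duality gives
$$H^{N+j}\big(G(-jp-x-r-c)\big)^\vee=\operatorname{Hom}(F\otimes V,O_{j+c})=0\qquad(j\ge-c).$$
The second estimate of Proposition 5.3 and ascending induction give the same contradiction. ∎

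**Corollary 7.4.** *For $p\gg0$, the objects $O_0,\dots,O_{r-1}$ are $\tau$-stable of phase $0$.*

*Proof.* Let $0\le k<r$. The object $\Phi O_k$ has phases $o(1)$ and mass $O(p^N)$, and $R(\Phi O_k)=o(p^N)$. Let $F$ be a stable subobject of the first HN factor of $O_k$, and let $Q$ be the cone of $F\to O_k$.

Both $\Phi F$ and $\Phi Q$ have phases $o(1)$ and mass $O(p^N)$. By (5.3), $R(\Phi Q)\ge-o(p^N)$. Hence $R(\Phi F)\le o(1)\,m(\Phi F)$, by Lemma 7.1(c).

Proposition 7.3 gives a nonzero map $O_j\to F$ with $0\le j<r$. Its composite with $F\to O_k$ is nonzero, because $\operatorname{Hom}(O_j,Q[-1])=0$. But $\operatorname{Hom}(O_j,O_k)=H^{j-k}(\mathcal O_X(k-j))$ vanishes unless $j=k$. So $O_k$ is a direct summand of $F$, and $O_k\cong F$. Its phase is $0$ because $\tilde b(\Phi O_k)=0$. ∎

### Conclusion

Fix a large $p$. Let $F$ be $\tau$-stable with phase in $[-\epsilon/2,\epsilon/2]$. If $R(\Phi F)\le\epsilon\,m(\Phi F)$, then Proposition 7.3 and Corollary 7.4 show that $F$ has phase $0$ and is one of $O_0,\dots,O_{r-1}$. Otherwise,
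$$\tilde R(\Phi F)\ge\tfrac\epsilon2\,|\tilde Z(\Phi F)|.$$
Proposition 3.2 therefore gives a rational full numerical stability condition on $\mathcal Ku(X_k)$, with central charge $(\tilde R+i\tilde b)\circ\Phi$.

This central charge is a linear combination of the functions $F\mapsto\chi(F\otimes\mathrm{Fr}_*\mathcal O_W(t)|_X)$. The class of $\mathrm{Fr}^*\mathrm{Fr}_*\mathcal O_W(t)$ is $\sum_j\overline S{}^j\Omega_W\otimes\mathcal O(t)$, and $\mathrm{Fr}^*$ multiplies $\operatorname{ch}_j$ by $p^j$. So $\operatorname{ch}(\mathrm{Fr}_*\mathcal O_W(t))$ is a polynomial in $H$ and the Chern classes of $W$. Hence the central charge has the form required in Proposition 3.3.

Since $A$ is smooth, the point $A\to k$ lifts to an injection of $A$ into the Witt vectors: lift étale coordinates to algebraically independent elements. Proposition 3.3 gives a full numerical stability condition on $\mathcal Ku(X_{\overline K})$. The fields $\overline K$ and $\mathbb C$ are algebraically closed of the same transcendence degree over $\operatorname{Frac}A$, so they are isomorphic over it. This proves Theorem 1.2.

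Theorem 1.1 is the case where $\mathcal V=0$ and $\mathcal E$ is a sum of line bundles. ∎
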